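\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\PP}{{\mathbb P}}
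\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\QZ}{\Q_\ell/\Z_\ell}
\newcommand{\ov}{\overline}
\newcommand{\et}{{\text{\rm \'et}}}
\newcommand{\tw}{{\rm tw}}
\newcommand{\fr}{{\rm fr}}
\newcommand{\cn}{{\rm cn}}
\newcommand{\Sm}{{\rm Sm}}
\newcommand{\SH}{{\rm SH}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{\'Etale descent for stacks over finite and local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Quillen--Lichtenbaum conjecture for algebraic stacks of dimension
at most two over a finite field, and of dimension at most one over a higher
local field, away from the residue characteristic. Thus $K$-theory with finite
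coefficients satisfies \'etale descent in the same range of degrees as for
schemes, however large the stabilizers are. In particular, the conjecture holds
for division algebras of arbitrary index over the corresponding function
fields. The proof derives Galois descent and proper base change for $K$-theory
from smoothness properties of families of vector bundles.
\end{abstract}
\maketitle

\section{Introduction}
A descent theorem for algebraic $K$-theory is only as useful as our knowledge
of the local objects of the topology. With finite coefficients, Nisnevich
descent leaves one with the $K$-theory of fields. \'Etale descent would leave
one with separably closed fields, whose $K$-theory was computed by Suslin.
Thomason \cite{Th1} proved that \'etale descent holds once the Bott element is
inverted. The Quillen--Lichtenbaum conjecture asserts that this inversion
changes nothing above a bound given by the cohomological dimension. For
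schemes, it follows from the norm residue theorem of Rost and Voevodsky; see
\cite{RO} and \cite{CM}.

For tame Deligne--Mumford stacks, Nisnevich descent is a theorem of Krishna and
{\O}stv{\ae}r \cite{KO}, and $cdh$-descent for homotopy $K$-theory is due to
Hoyois and Krishna \cite{HK}. Thomason \cite{Th2} had earlier obtained
isovariant \'etale descent for equivariant $K$-theory with the Bott element
inverted. Removing the inversion meets a new difficulty. The points of a stack
are gerbes, and the $K$-theory of a gerbe is built from that of division
algebras. The norm residue theorem applies to their Severi--Brauer varieties,
but the resulting bound grows with the index.

Motivic spectral sequences in this setting were constructed by Levine and
Serp\'e \cite{LS} and by Kahn and Levine \cite{KL}, who determined the first
terms when the index is square-free. For arbitrary index, the $K$-theory of
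division algebras over local fields is known by \cite{SY}, \cite{HLL} and
\cite{Ma}. The closest result to ours is Matsukawa's theorem over global fields
\cite{Ma}. It computes the low degrees and leaves a possible error in the
degrees from $4$ to the index minus $3$. We know of no published bound
independent of the index for function fields of surfaces over finite fields or
of $p$-adic curves. In cohomological dimension three, the expected bound
already implies Suslin's conjecture on $SK_1$ (Remark~\ref{remk:SK}). The goal
of this paper is to prove the expected bound for these fields, and hence for
stacks.

Call a finite field {\sl $0$-local}, and call a complete discretely valued
field {\sl $r$-local} if its residue field is $(r-1)$-local. Let $k$ be
$r$-local and let $\ell$ be a prime invertible in its last residue field. Let
$\sX$ be an algebraic stack of finite type over $k$ whose residue fields have
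transcendence degree at most $d$. Assume either that $r=0$ and $d\le 2$, or
that $r$ is arbitrary and $d\le 1$. Our main result,
Theorem~\ref{thm:main}, says that
\[
\pi_n\big(G(\sX)/\ell^\nu\big)\longrightarrow
\pi_n\big(L_{K(1)}G(\sX)/\ell^\nu\big)
\]
is bijective for $n\ge r+d$ and injective for $n=r+d-1$. Here $G$ is the
$K$-theory of coherent sheaves, and the target is its Bott inverted form. The
stack may be singular, wild, or have infinite stabilizers. The same statement
holds for the $K$-theory of perfect complexes if $\sX$ is a separated tame
Deligne--Mumford stack, as in \cite{KO}. The range is optimal. Among the
consequences are a computation of the higher $K$-groups of division algebras
over function fields of surfaces over finite fields, up to extensions and
uniquely divisible groups, and a Quillen--Lichtenbaum theorem for
Severi--Brauer schemes whose range does not depend on their dimension.

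The proof has three parts. In Section~\ref{section:cycles}, we treat surfaces
over an algebraically closed field, by combining Tsen's theorem with the method
of Suslin \cite{Su} and Suslin--Voevodsky \cite{SV}. The main part is the
descent to a finite field. In Section~\ref{section:Galois}, we use Kato's
conjecture, proved by Kerz and Saito \cite{KS}, and the recognition principle
of \cite{EHKSY1} to show that the obstruction depends only on a space of
geometric components of the moduli stack of bundles. In
Section~\ref{section:bundles}, we show that this space becomes discrete after
group completion, although the moduli stack is singular. For this we compare
two bundles by a general map, whose cokernel is a line bundle on a curve. This
device comes from the work of Artin and de Jong \cite{AdJ} and Lieblich
\cite{Li} on the period-index problem. Koll\'ar and Tian \cite{KT} use
deformation theory in a similar spirit to descend algebraic equivalence of
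one-cycles. Finally, Section~\ref{section:rigidity} proves proper base change
for the $K$-theory of stacky curves. It combines the rigidity argument of
Gabber and Suslin with the idea, due to Bhatt and Lurie, of Kan extending
$K$-theory from smooth algebras.

We do not prove the conjecture for stacks in general. Our arguments do not
cover dimension three, stacks over number fields, or coefficients at the
residue characteristic.

\section{Preliminaries}\label{section:prelim}
We fix a prime $\ell$, invertible on all schemes and stacks considered. Stacks
are algebraic, noetherian and quasi-separated. We write $K$ for the
non-connective $K$-theory of perfect complexes and $K^{\cn}$ for its connective
cover. On a regular stack, $K=K^{\cn}=G$. Limits and colimits of spaces and
spectra are homotopy limits and colimits. A spectrum is {\sl $n$-truncated} if
its homotopy groups vanish above degree $n$.

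Let $L$ denote $K(1)$-localization at $\ell$. For a spectrum $E$, put
\[
\Phi E=\fib\big(E/\ell\to LE/\ell\big).
\]
The functor $\Phi$ is exact and commutes with colimits, and $\Phi E=E/\ell$ if
$E$ is bounded above. If $\Phi E$ is $n$-truncated, then
$E/\ell^\nu\to LE/\ell^\nu$ is bijective on homotopy groups in degrees
$\ge n+2$ and injective in degree $n+1$, for every $\nu$. The same then holds
with coefficients in $\QZ$. We shall use the following known results.

\begin{thm}\label{thm:known}
$(i)$ If $F$ is a field with $\cd_\ell F\le c$, then $\Phi K(F)$ is
$(c-3)$-truncated \cite{RO}.

$(ii)$ Let $S$ be a noetherian algebraic space of finite dimension whose
residue fields have bounded $\ell$-cohomological dimension, and let $\sC$ be a
$\Perf(S)$-linear stable category. Then $U\mapsto LK(\sC_U)/\ell$ is a
Postnikov complete sheaf on $S_{\et}$ \cite[Theorem~7.14]{CM}.
\end{thm}

\begin{defn}
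A field $k$ has the property ${\rm QL}(c,d)$ if $\Phi K(D)$ is
$(c+e-3)$-truncated whenever $e\le d$ and $D$ is a finite-dimensional division
algebra over a finitely generated extension of $k$ of transcendence degree $e$.
\end{defn}

It is enough to check this for central division algebras of $\ell$-power
degree. Indeed, write $D=D_1\otimes D_2$ over its center, where $\deg D_1$ is a
power of $\ell$ and $\deg D_2$ is prime to $\ell$. Both composites of extension
and restriction of scalars between $K(D_1)$ and $K(D)$ are multiplication by
$(\deg D_2)^2$. Hence $K(D_1)/\ell\simeq K(D)/\ell$.

\begin{prop}\label{prop:devissage}
$(i)$ Let $\sX$ be a stack. If $\Phi K(D)$ is $n$-truncated for every
finite-dimensional division algebra $D$ over a residue field of $\sX$, then
$\Phi G(\sX)$ is $n$-truncated.

$(ii)$ Let $k$ have the property ${\rm QL}(c,d)$ with $d\le2$. Let $\sX$ be a
separated tame Deligne--Mumford stack of finite type and dimension at most $d$
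over $k$. Then $\Phi K(\sX)$ is $(c+d-3)$-truncated.
\end{prop}
\begin{proof}
For $(i)$, we use noetherian induction and may assume that $\sX$ is reduced. It
then has a non-empty open substack which is a gerbe over an integral affine
scheme \cite[Chapter~11]{LMB}. Let $\sG$ be the generic fiber of this gerbe,
over the residue field $\kappa$. Localization gives a fiber sequence
\[
\colim_{\sZ}G(\sZ)\to G(\sX)\to G(\sG),
\]
where $\sZ$ runs over a filtered family of proper closed substacks. Coherent
sheaves on $\sG$ have finite length, and their endomorphism rings have finite
dimension over $\kappa$. By d\'evissage, $G(\sG)$ is a direct sum of spectra
$K(D)$, one for each simple object. This proves $(i)$.

On the stacks in $(ii)$, $K/\ell$ agrees with $KH/\ell$, so it is nil-invariant
and has descent for abstract blow-up squares \cite{HK}. We may therefore assume
that $\sX$ is reduced. Lipman's resolution, which alternately normalizes and
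blows up the singular points, commutes with \'etale base change. It gives a
projective resolution $\sX'\to\sX$, which is an isomorphism outside a nowhere
dense closed substack $\sZ$ with nowhere dense inverse image $\sZ'$. Then
$\Phi K(\sX)$ is the fiber product of $\Phi G(\sX')$ and $\Phi K(\sZ)$ over
$\Phi K(\sZ')$. We conclude by $(i)$ and induction on the dimension.
\end{proof}

\subsection{Models of division algebras}\label{subsection:models}
Let $X$ be a regular integral scheme of dimension at most two, projective over
a field or a complete discrete valuation ring. Let $D$ be a central division
algebra over its function field, whose degree $N$ is a power of $\ell$. After
blowing up $X$, the class of $D$ comes from $H^2_{\et}(X-\Delta,\mu_N)$ for a
simple normal crossing divisor $\Delta$. Let $\sY\to X$ be the stack obtained
by taking the $N$-th root of each component of $\Delta$.

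The class extends to $H^2_{\et}(\sY,\mu_N)$ ({\sl cf.} \cite{Li}). Indeed, by
purity the obstruction is detected by the residues at the generic points of the
boundary, and these are multiplied by the ramification index $N$ on passing to
$\sY$. We call a $\mu_N$-gerbe $\sX\to\sY$ representing such an extension a
{\sl model} of $D$. It is a regular tame Deligne--Mumford stack with coarse
moduli map $\rho:\sX\to X$. Its geometric stabilizers are equal to $\mu_N$ over
$X-\Delta$. Over the regular locus of $\Delta$ they are central extensions of a
cyclic group, and hence abelian.

A sheaf on $\sX$ is {\sl twisted} if $\mu_N$ acts on it by the standard
character. The $K$-theory of twisted sheaves is a direct summand $K^{\tw}$ of
$K$, and its value on the generic gerbe is $K(D)$.

The double dual of a twisted coherent sheaf of positive rank is locally free.
The stabilizers act faithfully on its direct sum with the tautological line
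bundles of $\sY$. Hence $\sX$ is a quotient stack. By
\cite[Theorems~1.5 and~5.7]{OS}, it has a generating sheaf, and its Quot
functors are disjoint unions of projective schemes. Let $\sV$ be the twisted
part of a generating sheaf and fix an ample sheaf $\sO_X(1)$. We call the
bundles $\sW=\sV(-a)^{\oplus b}$ {\sl standard}. After any noetherian affine
base change, every twisted coherent sheaf is a quotient of a standard bundle,
with $a$ as large as we wish. Since $\rho_*$ is exact and commutes with base
change, Serre vanishing and the usual theorems on cohomology and base change
hold on $\sX$.

\section{Twisted cycles on surfaces}\label{section:cycles}
In this section, $k$ is algebraically closed and $\Delta^\bullet$ is the
standard cosimplicial scheme over $k$. Our aim is
Proposition~\ref{prop:geometric}. We begin with a form of the main argument of
\cite{SV}.

\begin{lem}\label{lem:SV}
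Let $Q$ be a presheaf with transfers on smooth $k$-schemes which is killed by a
power of $\ell$. Suppose that every section of $Q$ over a smooth scheme $T$
vanishes on some smooth $T'$ which is proper and surjective over $T$. Then the
complex $Q(\Delta^\bullet)$ is acyclic.
\end{lem}
\begin{proof}
The homology presheaves of $Q(\Delta^\bullet\times-)$ are homotopy invariant
and have transfers. By Suslin rigidity \cite[Theorem~7.20]{MVW}, their \'etale
sheafifications are constant. So this complex is \'etale locally equivalent to
the constant complex $Q(\Delta^\bullet)$. As \'etale cohomology with
coefficients in $\Z/\ell$ is homotopy invariant, we get
\[
R\Hom\big(Q(\Delta^\bullet),\Z/\ell\big)\simeq
R\Hom\big(Q,R\Gamma_{\et}(-,\Z/\ell)\big).
\]
\'Etale cohomology with these coefficients agrees with $h$-cohomology
\cite[\S10]{SV}. Smooth schemes form a basis of the $h$-topology by de Jong's
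theorem, and the $h$-sheafification of $Q$ is zero by assumption. Hence the
right side vanishes, and the lemma follows.
\end{proof}

Let $U$ be a smooth connected affine surface over $k$, and let $A$ be an
Azumaya algebra on $U$ whose degree $N$ is a power of $\ell$. We call a cycle
$\sum n_W[W]$ on a $U$-scheme {\sl twisted} if $\ind(A_{k(W)})$ divides $n_W$
for all $W$. A simple module over $A_{k(W)}$ has dimension
$N\cdot\ind(A_{k(W)})$. So $n[W]$ is twisted exactly when $Nn[W]$ is, up to
sign, the cycle of a coherent $A$-module supported on $W$. By Serre's Tor
formula, twisted cycles on $U$-schemes which are smooth over $k$ are therefore
preserved by pull-back along $U$-morphisms and by intersection with other
cycles, whenever these operations are defined. They are also preserved by
finite push-forward over $U$. We write $z^q_A(U,\bullet)$ for the subcomplex of
twisted cycles in Bloch's complex $z^q(U,\bullet)$.

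\begin{lem}\label{lem:cycles}
For $q\ge1$, the inclusion $z^q_A(U,\bullet)\to z^q(U,\bullet)$ is a
quasi-isomorphism.
\end{lem}
\begin{proof}
Put $e=\max(q-2,0)$ and $V=U\times\A^e$. Then $s=\dim V-q$ is $0$ or $1$. For a
smooth scheme $T$, let $Q(T)$ be the group of cycles on $V\times T$ which are
equidimensional of relative dimension $s$ over $T$, modulo the twisted ones.
By the remarks above, $Q$ is a presheaf with transfers, and it is killed by
$N$.

Let $T$ be connected and let $[W]$ be a generator of $Q(T)$. The generic fiber
of $W\to T$ has dimension at most one. By Tsen's theorem, $A$ splits at all of
its generic points after a finite extension of $k(T)$. Choose a smooth
alteration $T'\to T$ whose function field contains this extension. Every
component of the pull-back of $[W]$ dominates $T'$, so this pull-back is
twisted. Lemma~\ref{lem:SV} now shows that $Q(\Delta^\bullet)$ is acyclic.

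Let $c\in z^q(V,n)$ have twisted boundary. Suslin's moving lemma for the affine
variety $V$ (\cite[\S\S1--2]{Su}, \cite[Lecture~18]{MVW}) provides a chain map
$\lambda$ and a homotopy $h$ from the inclusion to $\lambda$, both defined on
the subcomplex generated by the components of $c$ and of its faces, such that
$\lambda$ takes values in equidimensional cycles. They are constructed as
signed sums of pull-backs along $V$-morphisms, so they preserve twisted cycles.
Hence $\lambda(c)$ is a cycle of $Q(\Delta^\bullet)$, and it is homologous to
$c$ in $z^q(V,\bullet)/z^q_A(V,\bullet)$. This quotient is therefore acyclic.

Finally, the pull-back to $V$ of a cycle of $z^q(U,\bullet)/z^q_A(U,\bullet)$
is a boundary. Restricting this relation to $U\times\{a\}$ for a general
$a\in\A^e(k)$ shows that the cycle itself is a boundary.
\end{proof}

\begin{prop}\label{prop:geometric}
Let $\sX$ be a Deligne--Mumford stack of finite type over $k$. Then
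$\Phi G(\sX)$ is $(-2)$-truncated if $\dim\sX\le1$, and $0$-truncated if
$\dim\sX=2$.
\end{prop}
\begin{proof}
Division algebras in transcendence degree at most one are commutative by
Tsen's theorem. By Theorem~\ref{thm:known}$(i)$ and
Proposition~\ref{prop:devissage}, it remains to show that $\Phi K(D)$ is
$0$-truncated when $D$ has $\ell$-power degree over the function field $F$ of
a surface.

Kahn and Levine \cite{KL} show that the homotopy coniveau tower of $K(U,A)$ has
the layers $z^q_A(U,\bullet)$ for $q\ge0$, naturally for \'etale maps. At the
generic point, we obtain a tower of presheaves on $(\Spec F)_{\et}$ whose
zeroth term is $F'\mapsto K(D_{F'})$ and whose $q$-th term is $q$-connective.
By Lemma~\ref{lem:cycles}, its $q$-th layer is $\Z(q)[2q]$ for $q\ge1$. The
zeroth layer is the discrete presheaf $F'\mapsto K_0(D_{F'})$, which is
torsion-free.

For a presheaf $E$, let $\epsilon(E)$ be the fiber of the map from $E(F)/\ell$
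to the \'etale hypercohomology of $E/\ell$. Since $\cd_\ell F\le2$, the value
of $\epsilon$ on the $q$-th term of the tower is $(q-3)$-connective. By the
norm residue theorem,
\[
\epsilon\big(\Z(q)[2q]\big)=
\big(\tau^{>q}R\Gamma_{\et}(F,\mu_\ell^{\otimes q})\big)[2q-1].
\]
This is zero for $q\ge2$ and $(-1)$-truncated for $q=1$. On the zeroth layer,
$\epsilon$ is the fiber of a map of $0$-truncated spectra. Hence
$\epsilon(K(D_{-}))$ is $0$-truncated. The map from the \'etale hypercohomology
of $K(D_{-})/\ell$ to $LK(D)/\ell$ has $(-3)$-truncated fiber: by
Theorem~\ref{thm:known}$(ii)$ this can be checked over a separable closure of
$F$, where it is Theorem~\ref{thm:known}$(i)$. The proposition follows.
\end{proof}

\section{Galois descent over finite fields}\label{section:Galois}
In this section and the next, $k$ is a finite field, $\ov k$ is an algebraic
closure and $\varphi$ is the Frobenius. The letter $k'$ denotes a finite
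extension of $k$ in $\ov k$. We build the motivic categories from the category
$\Sm_k$ of smooth quasi-projective $k$-schemes.

\subsection{Geometric components of presheaves}
Let $\sP(k)$ be the $\infty$-category of presheaves of spaces on $\Sm_k$ which
take finite disjoint unions to products. Sifted colimits in $\sP(k)$ are
computed objectwise, and all colimits are universal.

For $T\in\Sm_k$, let $\Pi T$ be the finite \'etale $k$-scheme of its geometric
connected components. The functor $\Pi$ preserves finite products and is left
adjoint to the inclusion of finite \'etale schemes. By left Kan extension, it
gives a localization $\Pi:\sP(k)\to\sP(k)$ onto the presheaves which invert all
the maps $T\to\Pi T$. Explicitly,
\begin{equation}\label{eqn:Pi}
(\Pi\sG)(k')=\colim_{T\to\sG}\,(\Pi T)(k').
\end{equation}
This functor preserves colimits and finite products. Since $\Pi\A^1=\Spec k$,
it identifies $\A^1$-homotopic maps. We call the maps which it inverts
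{\sl $\Pi$-equivalences}.

\begin{lem}\label{lem:connected}
Let $\sG'\to\sG$ be a map in $\sP(k)$. Suppose that for every $T\to\sG$ with
$T\in\Sm_k$, the fiber product $T\times_{\sG}\sG'$ is an object of $\Sm_k$
which is smooth over $T$ with non-empty, geometrically connected fibers. Then
$\sG'\to\sG$ is a $\Pi$-equivalence.
\end{lem}
\begin{proof}
Each map $T\times_{\sG}\sG'\to T$ is bijective on geometric components, and
$\sG'\to\sG$ is the colimit of these maps.
\end{proof}

We need to know that $\Pi$ is compatible with transfers. A {\sl framed
correspondence} from $T$ to $Y$ consists of a finite syntomic map $Z\to T$, a
trivialization of its cotangent complex in $K(Z)$, and a map $Z\to Y$. These
are the morphisms of a semiadditive $\infty$-category \cite{EHKSY1}. Let
$\sP^{\fr}(k)$ be the $\infty$-category of presheaves on it which take finite
sums to products, and let $h^{\fr}(Y)$ be the presheaf represented by $Y$.

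\begin{lem}\label{lem:framed}
Let $\sG\to\sG'$ be the localization of $\sG\in\sP^{\fr}(k)$ with respect to
the maps $h^{\fr}(Y)\to h^{\fr}(\Pi Y)$, $Y\in\Sm_k$. Then the underlying map
in $\sP(k)$ is $\sG\to\Pi\sG$.
\end{lem}
\begin{proof}
The underlying presheaf of $\sG'$ is local, so it suffices to show that the
underlying map is a $\Pi$-equivalence. The maps in $\sP^{\fr}(k)$ with this
property satisfy the two-out-of-three rule and are closed under sifted
colimits. They are closed under finite sums, because these are finite products.
Hence they are closed under all colimits and form a strongly saturated class.

It remains to see that this class contains $h^{\fr}(Y)\to h^{\fr}(\Pi Y)$. The
pull-back of this map along a correspondence $T\leftarrow Z\to\Pi Y$ is the
Weil restriction of $Z\times_{\Pi Y}Y$ along the finite flat map $Z\to T$. It
is smooth and quasi-projective over $T$. Each of its geometric fibers is an
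iterated affine bundle over a product of geometric components of $Y$. Thus
Lemma~\ref{lem:connected} applies.
\end{proof}

\subsection{The obstruction to Galois descent}
For a presheaf of spectra $E$ on $\Sm_k$, put $E(\ov k)=\colim E(k')$ and
\[
\delta(E)=\fib\Big(E(k)/\ell\to\big(E(\ov k)/\ell\big)^{h\varphi}\Big),
\]
where $(-)^{h\varphi}$ is the fiber of $1-\varphi$. The functor $\delta$
preserves colimits and lowers connectivity by at most two. We apply it to
motivic spectra through their underlying presheaves.

Let $f_q$ and $s_q$ be the effective covers and the slices in $\SH(k)$. Recall
that $s_0$ of the sphere is the motivic cohomology spectrum $H\Z$ \cite{Le}.
Consequently all slices are $H\Z$-modules, and so are the effective covers of
$H\Z$-modules. After localization at $\ell$, the category of $H\Z$-modules is
Voevodsky's category of motives \cite{HKO}. We write
$M(Y)=H\Z\wedge\Sigma^\infty Y_+$.

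\begin{prop}\label{prop:Kato}
$(i)$ The functor $\delta$ vanishes on $1$-effective $H\Z$-modules.

$(ii)$ For $Y\in\Sm_k$, the map $\delta M(Y)\to\delta M(\Pi Y)$ is an
equivalence.
\end{prop}
\begin{proof}
First let $Y$ be projective and connected of dimension $e$, and let $j\ge0$. By
duality, the sections of $M(Y)(j)/\ell$ over $k'$ form the motivic complex
$R\Gamma(Y_{k'},\Z/\ell(e+j))[2e]$. Over $\ov k$, it agrees with \'etale
cohomology by the norm residue theorem. Hence
\[
\delta\big(M(Y)(j)\big)=\fib\Big(R\Gamma(Y,\Z/\ell(e+j))\to
R\Gamma_{\et}(Y,\mu_\ell^{\otimes(e+j)})\Big)[2e].
\]
The residue fields of $Y$ have $\ell$-cohomological dimension at most $e+1$, so
this vanishes for $j\ge1$. After localization at $\ell$, the objects $M(Y)(1)$
with $Y$ smooth and projective generate the $1$-effective motives \cite{Bo}.
This proves $(i)$.

For $j=0$, the group $\pi_{a-2}\delta M(Y)$ is the $a$-th homology of the Kato
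complex, whose term of degree $a$ is
$\bigoplus_{y\in Y_{(a)}}H^{a+1}(k(y),\mu_\ell^{\otimes a})$. This homology is
$\Z/\ell$ for $a=0$, and it vanishes for $a>0$ by the main theorem of
\cite{KS}.

Now let $Y\in\Sm_k$ be any connected scheme. A dense open immersion induces a
map of motives with $1$-effective cone, so $\delta$ inverts it by $(i)$. By
Gabber's theorem on alterations, a dense open subscheme of $Y$ has a finite
flat cover of degree prime to $\ell$ which is open in a smooth projective
connected scheme $Y'$. Thus $\delta M(Y)$ is a retract of
$\delta M(Y')\simeq\Z/\ell[-2]$. For a closed point $y$ of $Y$, the composite
\[
\delta M(y)\to\delta M(Y)\to\delta M(\Pi Y)
\]
is the map on Frobenius coinvariants induced by a surjection of finite orbits.
It is an isomorphism between two copies of $\Z/\ell[-2]$. This proves $(ii)$.
\end{proof}

We now recall the recognition principle
\cite[Theorems~3.5.12 and~3.5.14]{EHKSY1}. There is an adjunction
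\[
\Sigma^{\fr}:\sP^{\fr}(k)\rightleftarrows\SH(k):\Omega^{\fr}
\]
such that $\Sigma^{\fr}h^{\fr}(Y)=\Sigma^\infty Y_+$ and $\Omega^{\fr}$ lifts
$\Omega^\infty$. It restricts to an equivalence between the grouplike
$\A^1$-invariant Nisnevich sheaves and the very effective spectra. An effective
spectrum is very effective if and only if its underlying sheaf of spectra is
connective \cite[Proposition~4]{Ba}.

\begin{thm}[\bf Galois descent]\label{thm:Galois}
Let $\sK\in\SH(k)$ satisfy $\PP^1\wedge\sK\simeq\sK$, and let $\sK(T)$ be
connective for every $T\in\Sm_k$. Suppose that the presheaf
$A=\Pi\Omega^\infty\sK$ is discrete. Then $\delta(\sK)\simeq\delta(A)$. In
particular, $\delta(\sK)$ is $0$-truncated if $A(k)\to A(\ov k)^{\varphi}$ is
injective, and $(-1)$-truncated if this map is bijective.
\end{thm}
\begin{proof}
The spectrum $f_0\sK$ is very effective and has the same underlying presheaf as
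$\sK$. By periodicity, $f_q\sK\simeq S^q\wedge\G_m^{\wedge q}\wedge f_0\sK$, so
its sections over fields are $q$-connective. By
Proposition~\ref{prop:Kato}$(i)$, we have $\delta(s_q\sK)=0$ for $q\ge1$. Thus
$\delta(f_1\sK)\simeq\delta(f_q\sK)$ is $(q-2)$-connective for all $q\ge1$, and
hence zero. It follows that
\[
\delta(\sK)\simeq\delta(s_0\sK)\simeq\delta(s_0\Sigma^{\fr}\sG),
\qquad\text{where }\sG=\Omega^{\fr}\sK.
\]

The functor $\delta s_0\Sigma^{\fr}$ preserves colimits. Its value on
$h^{\fr}(Y)$ is $\delta s_0M(Y)$, which is $\delta M(Y)$ by
Proposition~\ref{prop:Kato}$(i)$. By part $(ii)$ of that proposition, it
inverts the localization $\sG\to\sG'$ of Lemma~\ref{lem:framed}. Therefore
$\delta(\sK)\simeq\delta(s_0E)$ with $E=\Sigma^{\fr}\sG'$.

By Lemma~\ref{lem:framed}, the presheaf underlying $\sG'$ is $A$. It is
grouplike and $\A^1$-invariant. It inverts dense open immersions, so it is a
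Nisnevich sheaf. By the recognition principle, the sheaf of spectra underlying
$E$ is the Eilenberg--MacLane sheaf of $A$. Since $A(\G_m\times T)=A(T)$, the
contraction of $A$ is zero. Hence $f_1E=0$ and $s_0E=E$, which gives
$\delta(\sK)\simeq\delta(A)$.

Finally, the fiber of $A(k)\to A(\ov k)^{h\varphi}$ is $(-1)$-truncated in the
injective case and $(-2)$-truncated in the bijective case. Reduction modulo
$\ell$ raises these bounds by at most one.
\end{proof}

\section{Families of twisted bundles}\label{section:bundles}
Let $\rho:\sX\to X$ be a model as in \S\ref{subsection:models}, where $X$ is a
smooth, projective and geometrically connected curve or surface over the finite
field $k$. The presheaf $T\mapsto K^{\tw}(\sX\times T)$ on $\Sm_k$ satisfies
Nisnevich descent \cite{KO}. Since $\sX\times T$ is regular, it is connective
and homotopy invariant. By the projective bundle formula, it underlies a
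motivic spectrum $\sK$ with $\PP^1\wedge\sK\simeq\sK$. In this section we
verify the hypothesis of Theorem~\ref{thm:Galois} for
$A=\Pi\Omega^\infty\sK$.

Let $\sM\in\sP(k)$ send $T$ to the groupoid of twisted vector bundles on
$\sX\times T$. It is a commutative monoid under direct sum.

\begin{lem}\label{lem:completion}
The space $A(k')$ is the group completion of $(\Pi\sM)(k')$. Every element of
$\pi_0(\Pi\sM)(k')$ is a summand of the class of a standard bundle.
\end{lem}
\begin{proof}
The stack $\sX\times T$ has the resolution property. So the classifying space
of $\Omega^\infty\sK$ is Waldhausen's construction $|S_\bullet|$, where
$S_n(T)$ is the groupoid of twisted bundles with an $n$-step filtration by
subbundles. Direct sum gives maps $\sM^n\to S_n$, which form a simplicial map
from the bar construction of $\sM$. Taking the graded pieces is a retraction.
It is an $\A^1$-homotopy inverse, since the Rees construction functorially
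deforms a filtered bundle to the split one. As $\Pi$ preserves products and
colimits, $\Pi\sM\to A$ induces an equivalence of classifying spaces. This
proves the first claim.

By \eqref{eqn:Pi}, an element of $\pi_0(\Pi\sM)(k')$ comes from a bundle $E$ on
$\sX\times T$. We may replace $T$ by a dense affine open subscheme. There is
then an exact sequence $0\to E'\to\sW\to E\to0$ with $\sW$ standard, and the
Rees construction gives $[E]+[E']=[\sW]$.
\end{proof}

\begin{prop}\label{prop:curves}
If $X$ is a curve, then $A$ is discrete and $A(k)=A(\ov k)^\varphi$.
\end{prop}
\begin{proof}
Coherent sheaves on $\sX$ have no $H^2$, so $\sM$ is a smooth algebraic stack.
Let $\sU$ be a quasi-compact open substack. Choose a standard $\sW$ such that
every geometric point $E$ of $\sU$ is a quotient of $\sW$ and has
$\Ext^1(\sW,E)=0$. The surjections $\sW\to E$ with $E$ in $\sU$ form a
quasi-projective scheme $P$. It is open and fiberwise non-empty in a vector
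bundle over $\sU$. Hence $P$ is smooth, and $\Pi\sU=\Pi P$ by
Lemma~\ref{lem:connected}.

Thus $\Pi\sM$ is a filtered colimit of finite \'etale schemes. It is therefore
discrete, and $(\Pi\sM)(k)=(\Pi\sM)(\ov k)^\varphi$. By
Lemma~\ref{lem:completion}, $A$ is obtained from $\Pi\sM$ by inverting the
standard bundles. These are defined over $k$, so both properties pass to $A$.
\end{proof}

For the next three results, $X$ is a surface. Two twisted bundles on
$\sX_\Omega$, where $\Omega$ is algebraically closed, have the {\sl same type}
if their fibers at every point are isomorphic as representations of the
stabilizer.

\begin{lem}\label{lem:Bertini}
Let $E$ and $E'$ have the same type, and suppose that
$\rho_*{\mathcal H}om(E',E)$ is globally generated. Then a general map
$\theta:E'\to E$ is generically invertible and has corank at most one at every
point.
\end{lem}
\begin{proof}
Let $x$ be a closed point with stabilizer $G_x$. Since $\rho_*$ is exact,
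$\Hom(E',E)$ surjects onto $\Hom_{G_x}(E'_x,E_x)$. The latter is a product of
spaces of square matrices, one for each irreducible representation occurring
in $E_x$. In particular, a general $\theta$ is invertible at any given finite
set of points. This deals with the singular points of $\Delta$, and gives
generic invertibility.

Over $X-\Delta$, only one character occurs, and the maps of corank at least two
have codimension at least four. Over the regular locus of $\Delta$, all
irreducible representations have dimension one, and the maps of corank at least
two have codimension at least two. In both cases the codimension exceeds the
dimension of the stratum. A dimension count finishes the proof.
\end{proof}

Let $\sB\subset\sM\times\sM$ consist of the pairs $(E,E')$ of positive rank
which have the same type on all geometric fibers. The type of a bundle is
determined by the multiplicities of the eigenvalues of the stabilizer elements,
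and these are locally constant on the inertia stack of
$(\sX\times T)_{\ov k}$. So the condition defining $\sB$ is open and closed on
$T$. In other words, $\sM\times\sM$ is the coproduct of $\sB$ and a complement
in $\sP(k)$. It follows that $(\Pi\sB)(k')$ is a union of components of
$(\Pi\sM)(k')^2$ which contains the diagonal in positive rank, and that
membership in it can be tested after enlarging $k'$.

Call a subpresheaf of $\sB$ {\sl finitely generated} if it is the image of a
map $T\to\sB$ with $T\in\Sm_k$. Then $\sB$ is the filtered union of these
subpresheaves. The next lemma replaces the smoothness of $\sM$.

\begin{lem}\label{lem:key}
Let $\sB_0\subset\sB$ be finitely generated. There are an integer $m$ and an
\'etale $k$-scheme $J$ such that the map
\[
\Pi\sB_0\to A,\qquad(E,E')\mapsto[E]-[E'(-m)],
\]
factors through $J$ in $\sP(k)$.
\end{lem}
\begin{proof}
If $E$ and $E'$ have the same type, the stabilizers act trivially on
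$\det E\otimes(\det E'(-m))^{-1}$. So this line bundle is $\rho^*\sN$ for a
line bundle $\sN$ on $X$, and the same holds in families. We apply Serre's
theorems to the family generating $\sB_0$. Choosing first $m$ and then a
standard bundle $\sW$, we can arrange that all geometric fibers of sections of
$\sB_0$ satisfy the following conditions.
\begin{enumerate}
\item[(a)] The sheaf $\rho_*{\mathcal H}om(E'(-m),E)$ is globally generated and
has no higher cohomology.
\item[(b)] $H^1(X,\sN)=0$.
\item[(c)] The bundle $E$ is a quotient of $\sW$, and the groups
$\Ext^i(\sW,E)$ and $\Ext^i(\sW,E'(-m))$ vanish for $i>0$.
\end{enumerate}

Let $\sB_1$ classify sections $(E,E')$ of $\sB_0$ together with a surjection
$\sW\to E$ and a map $\theta:E'(-m)\to E$ which satisfies the conclusion of
Lemma~\ref{lem:Bertini} on every geometric fiber. By (a), (c) and that lemma,
every pull-back of $\sB_1\to\sB_0$ to a smooth scheme is open and fiberwise
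non-empty in a vector bundle. Hence $\Pi\sB_1\simeq\Pi\sB_0$ by
Lemma~\ref{lem:connected}.

Given a section of $\sB_1$ over $T$, the section $\det\theta$ of $\sN$ defines
a relative effective Cartier divisor $Z\subset X\times T$. \'Etale locally on
$\sX\times T$, the map $\theta$ has the form ${\rm diag}(1,\dots,1,g)$. We thus
have an exact sequence
\begin{equation}\label{eqn:cokernel}
0\to E'(-m)\xrightarrow{\theta}E\to\sL\to0,
\end{equation}
where $\sL$ is a line bundle on $\sZ=\rho^{-1}(Z)$. It is a quotient of $\sW$,
and $\Ext^1(\sW,\sL)=0$ on the fibers by (c).

Let $H$ be the scheme of effective divisors $Z\subset X$ with
$H^1(X,\sO(Z))=0$. It is smooth over $\Pic_{X/k}$. Since $k$ is perfect, the
reduced Picard scheme is smooth, and hence so is $H_{\rm red}$. Let $P$
classify points $Z$ of $H_{\rm red}$ together with a quotient $\sW\to\sL$,
where $\sL$ is a line bundle on $\sZ$ such that $\Ext^1(\sW,\sL)=0$ on the
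fibers. It is locally closed in the product of $H_{\rm red}$ and a Quot scheme,
so it is a disjoint union of quasi-projective schemes.

The scheme $P$ is smooth over $H_{\rm red}$. Indeed, the family $\sZ$ is flat,
and its fibers are tame stacks of dimension one. So $H^2(\sZ,\sO)=0$, and $\sL$
lifts along any small extension of the base. The surjection from $\sW$ then
lifts because $\Ext^1(\sW,\sL)=0$. Thus $P$ is smooth over $k$.

Since objects of $\Sm_k$ are reduced, (b) shows that our construction defines a
map $\sB_1\to P$. The universal quotient defines a map
$P\to\Omega^\infty\sK$. By additivity applied to \eqref{eqn:cokernel}, their
composite is homotopic to $[E]-[E'(-m)]$. We apply $\Pi$ and take $J=\Pi P$.
\end{proof}

\begin{prop}\label{prop:surfaces}
If $X$ is a surface, then $A$ is discrete and $A(k)\to A(\ov k)$ is injective.
\end{prop}
\begin{proof}
Consider a map from a connected finite complex $W$ to a component of
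$(\Pi\sM)(k')$ of positive rank, and choose a point $e'$ in this component.
Then $W\times\{e'\}$ maps to $(\Pi\sB)(k')$. This map factors through
$(\Pi\sB_0)(k')$ for some finitely generated $\sB_0$. By Lemma~\ref{lem:key}, a
translate of the map $W\to A(k')$ factors through the set $J(k')$. Hence
$W\to A(k')$ is null-homotopic.

The part of rank zero is a point. It follows that $(\Pi\sM)(k')\to A(k')$ is
zero on homology in positive degrees. By Lemma~\ref{lem:completion} and the
group completion theorem, $H_*(A(k'))$ is generated by translates of the image
of this map. So the components of the infinite loop space $A(k')$ are acyclic,
and hence contractible.

Now let $e_1,e_2\in\pi_0(\Pi\sM)(k)$ have the same image in $A(k')$. By
Lemma~\ref{lem:completion}, after adding a standard bundle to both, we can
assume that they have positive rank and agree in $\pi_0(\Pi\sM)(k')$. Then
$(e_1,e_2)$ and $(e_2,e_2)$ lie in $\pi_0(\Pi\sB)(k)$. For a suitable finitely
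generated $\sB_0$, they lift to elements of $\pi_0(\Pi\sB_0)(k)$ which agree
over $k'$. The map $J(k)\to J(k')$ is injective because $J$ is a scheme. Hence
\[
[e_1]-[e_2(-m)]=[e_2]-[e_2(-m)]\quad\text{in }A(k),
\]
and so $[e_1]=[e_2]$.
\end{proof}

\begin{thm}\label{thm:finite}
Every finite field has the property ${\rm QL}(1,2)$.
\end{thm}
\begin{proof}
Let $D$ be a central division algebra of $\ell$-power degree over a finitely
generated field $F$ of transcendence degree $e\le2$. We show by induction on
$e$ that $\Phi K(D)$ is $(e-2)$-truncated. For $e=0$, the algebra is
commutative and Theorem~\ref{thm:known}$(i)$ applies.

For $e=1,2$, let $k$ be the field of constants of $F$ and choose a model $\sX$
of $D$. By Theorem~\ref{thm:known}$(ii)$, we have
$LK^{\tw}(\sX)/\ell\simeq(LK^{\tw}(\sX_{\ov k})/\ell)^{h\varphi}$. This gives a
fiber sequence
\[
\delta(\sK)\to\Phi K^{\tw}(\sX)\to
\big(\Phi K^{\tw}(\sX_{\ov k})\big)^{h\varphi}.
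\]
The first term is $(e-2)$-truncated by Theorem~\ref{thm:Galois} and
Propositions~\ref{prop:curves} and~\ref{prop:surfaces}. The last term is
$(e-2)$-truncated by Proposition~\ref{prop:geometric}. Hence so is the middle
term. Now consider the localization sequence
\[
\colim_{\sZ\subsetneq\sX}\Phi G^{\tw}(\sZ)\to\Phi K^{\tw}(\sX)\to\Phi K(D).
\]
Its first term is $(e-3)$-truncated, by induction and
Proposition~\ref{prop:devissage}$(i)$. The theorem follows.
\end{proof}

\section{Proper base change for stacky curves}\label{section:rigidity}
Let $R$ be a complete discrete valuation ring with residue field $k$, which is
now arbitrary. Let $\sX$ be a regular tame Deligne--Mumford stack, proper and
flat over $R$ with fibers of dimension at most one. We assume that $\sX$ is a
quotient stack with projective coarse moduli scheme. For an $R$-algebra $B$,
put $\Psi(B)=K^{\cn}(\sX_B)/\ell$. Since $\sX_B$ has the resolution property,
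this is computed by vector bundles. The proof of the next lemma is the argument
of Gabber and Suslin; see \cite{Ga} and \cite[\S4]{SV}.

\begin{lem}\label{lem:rigid}
Let $S$ be the henselization of a smooth $R$-algebra at a $k$-rational point.
Then $\Psi(R)\to\Psi(S)$ is an equivalence.
\end{lem}
\begin{proof}
Put $H=\pi_i\Psi$. This functor is killed by $\ell^2$, commutes with filtered
colimits, and is homotopy invariant on ind-smooth $R$-algebras. We identify $S$
with the henselization of $R[t_1,\dots,t_n]$ at the origin of the closed fiber.
It suffices to show that the endomorphism of $S$ which sends all $t_j$ to zero
acts as the identity on $H(S)$. Every element of $H(S)$ comes from an \'etale
neighborhood of the origin. Changing one coordinate at a time, we are reduced
to the following claim. If $C$ is affine and \'etale over $\A^1_S$, then two
sections $s_0,s_1$ of $C$ over $S$ through the same closed point $c$ induce the
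same map $H(C)\to H(S)$.

We may shrink $C$ around $c$, so we assume that $C$ and its closed fiber are
connected. Let $\ov C\supset C$ be the normalization of $\PP^1_S$ in $C$, and
let $Z_i$ be the image of $s_i$. The finite $S$-modules
$H^1(\ov C,\sO(mZ_0))$ form a sequence of surjections, which is eventually
constant. So for large $m$ the sheaf $\sO(mZ_0)$ has a section generating it
along $Z_0$. This section defines a map $\ov C\to\PP^1_S$ which contracts
exactly those components of the closed fiber that miss $c$. Let $C'$ be its
Stein factorization. After shrinking again, $C$ is open in $C'$ and its
complement $C_\infty$ is finite over $S$.

An effective divisor $Z\subset C$ which is finite over $S$ is also flat over
$S$. Restriction to $Z$ followed by push-forward defines
$\tau_Z:H(C)\to H(S)$. This is additive in $Z$, because line bundles on finite
$S$-schemes are trivial. By homotopy invariance, it is constant in families
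parametrized by $\A^1$. The group of such divisors modulo homotopy is the
relative Picard group $\Pic(C',C_\infty)$ \cite[Theorem~3.1]{SV}. Kummer theory
embeds $\Pic(C',C_\infty)/\ell^2$ into $H^2_{\et}(C',j_!\mu_{\ell^2})$, where
$j:C\to C'$ is the inclusion. By proper base change, the last group can be
computed on the closed fiber, where $Z_0$ and $Z_1$ agree. Hence $Z_0-Z_1$ is
divisible by $\ell^2$, and $\tau_{Z_0}=\tau_{Z_1}$.
\end{proof}

\begin{thm}[\bf Proper base change]\label{thm:base-change}
The restriction map $K(\sX)/\ell\to K^{\cn}(\sX_k)/\ell$ is an equivalence.
\end{thm}
\begin{proof}
Let $I$ be the category of smooth $R$-algebras $B$ with an $R$-algebra map
$B\to k$. It has finite coproducts, so it is sifted. For every smooth algebraic
stack $\sY$ over $R$ with affine diagonal, not necessarily quasi-compact, one
has $\colim_I\sY(B)\simeq\sY(k)$. This is a result of Mathew
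\cite[Proposition~A.0.4]{EHKSY2}.

We apply it to the stack $S_n$ of vector bundles on $\sX$ with an $n$-step
filtration by subbundles. This stack is algebraic, with charts given by Quot
schemes, and it has affine diagonal. It is smooth, because the obstructions to
deformation lie in the second cohomology of a coherent sheaf on a tame stack of
dimension at most one. Realizing $S_\bullet$, we obtain
$\colim_I\Psi(B)\simeq\Psi(k)$.

Let $B^h$ be the henselization of $B$ at the given point. Consider the maps
\[
\Psi(R)\xrightarrow{u}\colim_I\Psi(B)\xrightarrow{v}\colim_I\Psi(B^h)
\xrightarrow{w}\Psi(k).
\]
We have just seen that $wv$ is an equivalence. The map $vu$ is an equivalence
by Lemma~\ref{lem:rigid}, since $I$ is weakly contractible. Hence all three
maps are equivalences.
\end{proof}

\begin{cor}\label{cor:local}
If $k$ has the property ${\rm QL}(c,1)$ with $c\ge1$, then the fraction field
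$k_1$ of $R$ has the property ${\rm QL}(c+1,1)$.
\end{cor}
\begin{proof}
Let $D$ be a central division algebra of $\ell$-power degree over a finitely
generated extension $F$ of $k_1$ of transcendence degree $e\le1$. We show by
induction on $e$ that $\Phi K(D)$ is $(c+e-2)$-truncated. By resolution of
singularities in dimension two, $F$ is the function field of a regular
projective flat $R$-scheme. Let $\sX$ be a model of $D$ over such a scheme.

By Proposition~\ref{prop:devissage}$(ii)$, $\Phi K(\sX_k)$ is
$(c+e-3)$-truncated. The fiber of $K^{\cn}(\sX_k)\to K(\sX_k)$ is
$(-2)$-truncated, so $\Phi$ takes it to a $(-1)$-truncated spectrum. Since
$c+e-2\ge-1$, Theorem~\ref{thm:base-change} shows that $\Phi K(\sX)$ is
$(c+e-2)$-truncated.

The residue field of a non-generic point of $\sX$ either has transcendence
degree at most $e$ over $k$, or is finite over $k_1$. The second case occurs
only for $e=1$. By the hypothesis, the induction and
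Proposition~\ref{prop:devissage}$(i)$, $\Phi G(\sZ)$ is $(c+e-3)$-truncated for
every proper closed substack $\sZ$. The localization sequence now gives the
result, as in the proof of Theorem~\ref{thm:finite}.
\end{proof}

\section{\'Etale descent and its applications}\label{section:main}
We now put the previous sections together and draw some consequences.

\begin{thm}[\bf Quillen--Lichtenbaum for stacks]\label{thm:main}
Let $k$ be an $r$-local field and let $\ell$ be invertible in its last residue
field. Suppose that $r=0$ and $d\le2$, or that $r\ge0$ and $d\le1$. Let $E$ be
one of the following spectra.
\begin{enumerate}
\item[$(i)$] $K(D)$, where $D$ is a finite-dimensional division algebra over a
finitely generated extension of $k$ of transcendence degree at most $d$.
\item[$(ii)$] $G(\sX)$, where $\sX$ is an algebraic stack of finite type over
$k$ whose residue fields have transcendence degree at most $d$.
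\item[$(iii)$] $K(\sX)$, where $\sX$ is a separated tame Deligne--Mumford stack
of finite type and dimension at most $d$ over $k$.
\end{enumerate}
Then for all $\nu\ge1$, the map
$\pi_n(E/\ell^\nu)\to\pi_n(L_{K(1)}E/\ell^\nu)$ is bijective for $n\ge r+d$ and
injective for $n=r+d-1$.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:finite} and repeated use of Corollary~\ref{cor:local}, the
field $k$ has the property ${\rm QL}(r+1,d)$. Together with
Proposition~\ref{prop:devissage}, this shows that $\Phi E$ is
$(r+d-2)$-truncated in each case.
\end{proof}

\begin{cor}[\bf \'Etale descent]\label{cor:descent}
Let $\sX$ be as in Theorem~\ref{thm:main}$(iii)$, with coarse moduli space $X$.
Then the map
\[
K(\sX)/\ell^\nu\to
{\mathbb H}_{\et}\big(X,\;U\mapsto K(\sX\times_XU)/\ell^\nu\big)
\]
is bijective on $\pi_n$ for $n\ge r+d$ and injective for $n=r+d-1$.
\end{cor}
\begin{proof}
The presheaf $U\mapsto LK(\sX\times_XU)/\ell$ has hyperdescent by
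Theorem~\ref{thm:known}$(ii)$. So for $\nu=1$, the fiber of our map is the
fiber of the map from $\Phi K(\sX)$ to the hypercohomology of
$U\mapsto\Phi K(\sX\times_XU)$. Both are $(r+d-2)$-truncated. The general case
follows by induction on $\nu$.
\end{proof}

The theorem also applies to $K(X,A)$ for an Azumaya algebra $A$ on a smooth
scheme $X$ of dimension at most $d$, since this is a summand of the $G$-theory
of a gerbe over $X$. In the next result, the Quillen--Lichtenbaum theorem for
schemes would give bijectivity only for $n\ge\dim Y$.

\begin{cor}\label{cor:SB}
Let $Y$ be a Severi--Brauer scheme of any relative dimension over a smooth
surface $X$ over a finite field. Then
$\pi_n(K(Y)/\ell^\nu)\to\pi_n(LK(Y)/\ell^\nu)$ is bijective for $n\ge2$ and
injective for $n=1$. If $X$ is projective, then $K_n(Y)\otimes\Z_{(\ell)}$ is
the direct sum of a finite group and a $\Q$-vector space for every $n\ge1$.
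\end{cor}
\begin{proof}
By Quillen's theorem, $K(Y)$ is a direct sum of spectra $K(X,A^{\otimes i})$.
This gives the first claim. If $X$ is projective, the groups
$H^i_{\et}(Y,\QZ(j))$ are finite for $2j>i$ by Deligne's theorem on weights.
The descent spectral sequence and the first claim show that $K_n(Y;\QZ)$ is
finite for $n\ge1$. Hence $K_n(Y)\otimes\QZ=0$, and the $\ell$-primary torsion
of $K_n(Y)$ is finite. This implies the second claim.
\end{proof}

\begin{cor}\label{cor:groups}
Let $F$ be the function field of a surface over a finite field, and let $D$ be
any central division algebra over $F$. For $n\ge3$,
\[
K_n(D)\otimes\Z_{(\ell)}\cong\big(K_n(F)\otimes\Q\big)\oplus T_n.
\]
Here, for $j\ge2$, one has $T_{2j}\cong H^1(F,\QZ(j+1))$ and an exact sequence
\[
0\to H^2(F,\QZ(j+1))\to T_{2j-1}\to H^0(F,\QZ(j))\to0.
\]
\end{cor}
\begin{proof}
Extend $D$ to an Azumaya algebra $A$ on a smooth affine surface $U$. By
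Theorem~\ref{thm:known}$(ii)$, there is a spectral sequence
\begin{equation}\label{eqn:SS}
H^i_{\et}(U,\QZ(j))\Rightarrow\pi_{2j-i}\big(LK(U,A);\QZ\big).
\end{equation}
By Theorem~\ref{thm:main}, its abutment is $K_{2j-i}(U,A;\QZ)$ for $2j-i\ge2$.
The Frobenius weights on $H^m(U_{\ov k},\Q_\ell)$ are at most $\min(2m,4)$, so
the terms with $2j-i\ge3$ are finite. As in the previous proof, for $n\ge3$ the
group $K_n(U,A)\otimes\Z_{(\ell)}$ is the direct sum of its maximal divisible
subgroup, which is a $\Q$-vector space, and the finite group
$K_{n+1}(U,A;\QZ)$.

This decomposition is canonical, so it passes to the colimit over $U$. We have
$K_n(D)\otimes\Q\cong K_n(F)\otimes\Q$ and $T_n=K_{n+1}(D;\QZ)$. Finally,
$H^i(F,\QZ(j))$ vanishes for $i>3$, and for $i=3$ unless $j=2$ \cite{Ka}. The
description of $T_n$ now follows from \eqref{eqn:SS}.
\end{proof}

\begin{remk}\label{remk:SK}
Let $D$ be a central division algebra over any field $F$ with
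$\cd_\ell F\le3$, and suppose that $\Phi K(D)$ is $0$-truncated. The spectral
sequence \eqref{eqn:SS} for $F$ shows that the kernel of
$K_2(D;\QZ)\to H^0(F,\QZ(1))$ is the divisible group $H^2(F,\QZ(2))$. This map
is the Bockstein followed by the reduced norm, so its kernel surjects onto the
$\ell$-primary part of $SK_1(D)$. The latter is killed by the index, and hence
vanishes. Thus an extension of Theorem~\ref{thm:main}$(i)$ to all fields of
cohomological dimension three would include Suslin's conjecture.
\end{remk}

\begin{exm}
The range in Theorem~\ref{thm:main} cannot be improved. For a finite field
$k_0$, the group $\pi_{-1}(LK(k_0)/\ell)=H^1(k_0,\Z/\ell)$ is non-zero, while
$\pi_{-1}(K(k_0)/\ell)=0$. If $k$ is $r$-local with last residue field $k_0$,
then rigidity and localization show that $\Sigma^{r+d}K(k_0)/\ell$ is a direct
summand of $K(\G_{m,k}^d)/\ell$. So surjectivity fails in degree $r+d-1$ for
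$\sX=\G_{m,k}^d$.
\end{exm}

\end{document}
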